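# A smooth surface metric with no local $C^2$ isometric immersion in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a $C^\infty$ Riemannian metric on a surface such that no neighbourhood of a given point has a $C^2$ isometric immersion in $\mathbb R^3$. The Gauss curvature can be made to vanish at that point to any prescribed order $\ell\ge2$. Finite-order vanishing of the curvature therefore does not imply local embeddability. The main step shows that certain $C^2$ immersions are automatically smooth on a negatively curved region surrounded by positive curvature.

## 1. Introduction

Schläfli's problem asks whether a smooth metric $g$ on a surface can be realized in $\mathbb R^3$ near a given point $o$. Let $K$ denote the Gauss curvature. Throughout, "smooth" means $C^\infty$.

### Previous results

A $C^1$ realization always exists (Nash–Kuiper). A smooth one exists if $g$ is analytic (Janet–Cartan) or if $K(o)\ne0$. C.-S. Lin obtained $C^k$ realizations, for every finite $k$, when $K\ge0$ [8] and when $dK(o)\neq0$ [9].

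Later work assumed that $K$ vanishes to finite order, together with a condition on its sign or its zero set:

- classes of metrics with $K\le 0$ (Han–Hong–Lin [4]);
- a single zero curve (Han [3], Khuri [6]);
- two transverse zero curves (Han–Khuri [5]);
- two tangent zero curves (T.-Y. Lin [10]).

Khuri [7, Theorem 1.3] treated critical points at which $\operatorname{Hess}K$ is nondegenerate or has a negative eigenvalue. In the remark following that theorem he states the general conjecture, which for the embedding problem says that finite-order vanishing of $K$ suffices.

In the negative direction, Pogorelov [15] and Nadirashvili–Yuan [12] constructed metrics of class $C^{2,1}$ with no local $C^2$ realization. The preprint [11] announced a smooth metric with no $C^3$ realization, but [12] and [5] later listed the smooth problem as open. In September 2026, OpenAI [13] constructed a smooth metric, Euclidean to infinite order at $o$, with no local $C^\infty$ realization. That theorem does not cover immersions of finite regularity, or curvature vanishing to finite order.

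### New results

**Theorem 1.** *Let $g_0$ be a smooth metric with curvature $K_0$. Let $\Sigma$ be a smooth arc through $o$ with nonzero geodesic curvature. Let $\rho$ be the signed distance to $\Sigma$, positive on the side to which the curvature vector points. Suppose that, near $o$,*
$$K_0=0\ \text{ and }\ dK_0=0\ \text{ on }\Sigma,\qquad K_0>0\ \text{ where }\rho>0 .$$
*Then there are smooth metrics $g$, arbitrarily $C^\infty$-close to $g_0$ and with the same Taylor series at $o$, such that no neighbourhood of $o$ has a $C^2$ isometric immersion in $\mathbb R^3$.*

For example, let $g_0=d\rho^2+f(\rho)^2d\vartheta^2$, where $f''=-K_0(\rho)f$, $f(0)=1$ and $f'(0)=-1$. Taking $K_0=\kappa\rho^\ell$ with $\kappa>0$, or $K_0=e^{-1/\rho^2}$, gives part (a) below.

**Corollary 2.** (a) *For every integer $\ell\geq2$ there is a smooth metric with no local $C^2$ isometric immersion in $\mathbb R^3$ at $o$, for which the first nonzero Taylor term of $K$ at $o$ has degree $\ell$. There is also an example that is Euclidean to infinite order at $o$.*

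(b) *A 2-jet of $K$ at $o$ occurs for some smooth metric with no local $C^2$ isometric immersion if and only if $K(o)=0$, $dK(o)=0$, and $\operatorname{Hess}K(o)$ is positive semidefinite and degenerate.*

In (b), the "if" part uses $K_0=\kappa\rho^2$ and $K_0=\rho^3$. The "only if" part is the classical case $K(o)\ne0$ together with [7, 8, 9].

The class $C^2$ cannot be replaced by $C^1$, and the order $\ell=2$ cannot be replaced by $\ell=1$. The corollary disproves the finite-order conjecture, so the hypotheses on the zero set in [5, 10] cannot simply be dropped. The remark in [7] also asserts, without proof, that the method there extends to every nonzero Hessian. The case $\ell=2$ shows that this extension is false.

The curvature of our examples changes sign. We make no claim about metrics with $K\le0$ or about $C^{1,1}$ immersions.

### Method

From [13] we take the overall scheme: use an island of negative curvature, propagate estimates into it from two sides, and apply Baire's theorem to perturbations in the middle. The estimates in [13] concern smooth solutions and start from $C^8$ bounds. Three things are different here.

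1. We write the immersion equations as two conservation laws and prove regularity, with uniform estimates, starting from $C^2$ immersions (§§2–4). The energy method is that of Friedrichs [2].
2. The final obstruction (§5) is a quantitative form of the theorem of Petrunin and Stadler [14] that strictly saddle surfaces are locally metric-minimizing.
3. We place the islands in the gaps of a Cantor-like subset of $\Sigma$ (§6). A convexity argument then excludes degenerate second fundamental forms, and $K$ need not be flat at $o$. The idea of accumulating obstructions at a point is Pogorelov's.

The proof of Theorem 1 uses no result of [11], [13] or [14].

## 2. A pair of conservation laws

Let
$$g=dx^2+G(t,x)^2dt^2 \tag{2.1}$$
be a smooth metric on a closed rectangle $Q$, so that $K=-G_{xx}/G$. Let $X$ be a $C^2$ isometric immersion with second fundamental form $\mathrm{II}$. Put
$$e_1=X_x,\quad e_2=X_t/G,\quad \nu=e_1\times e_2,\quad N=\mathrm{II}(\partial_x,\partial_x),\quad M=\mathrm{II}(\partial_x,\partial_t).$$
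Then
$$de_1=G_x\,dt\;e_2+(N\,dx+M\,dt)\,\nu. \tag{2.2}$$
Gauss's equation $\det \mathrm{II}=K\det g$ holds at this regularity, because $d\langle de_1,e_2\rangle=-\langle de_1\wedge de_2\rangle$ holds weakly for $C^1$ frames.

Where $N\neq0$, put $u=-M/N$. Call $X$ *normalized* if $N>0$ and the third component $\nu^3$ is positive on $Q$. Assume this. Let $z=X^3$, $p=z_x$ and $c=\sqrt{1-p^2}>0$. There are $C^1$ angles $\phi,\theta$ with
$$e_1=(c\cos\phi,c\sin\phi,p),\qquad e_2=\cos\theta\, f_1+\sin\theta\, f_2,$$
where $f_1=(-\sin\phi,\cos\phi,0)$ and $f_2=e_1\times f_1$. Then $\nu^3=c\cos\theta$ and $de_1=c\,d\phi\, f_1+c^{-1}dp\,f_2$. Define
$$y=\frac{\tan\theta}{c^2},\qquad R(p,y)=\sqrt{c^{-2}+c^2y^2},\qquad H(t,p,x,y)=G(t,x)R(p,y).$$
One has $R=1/(c\cos\theta)$, $R_y=c\sin\theta$ and $R_{yy}=R^{-3}$. The $e_2$-component of (2.2), the identity $z_t=Gc\sin\theta$, and the third component of (2.2) give, in turn,
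$$d\phi=H_x\,dt-y\,dp,\qquad d(z-px)=H_y\,dt-x\,dp,\qquad dp=H_{xy}\,dt+\frac{N\,dx+M\,dt}{R}. \tag{2.3}$$

Since $p_x=N/R>0$, the functions $(t,p)$ are $C^1$ coordinates. The first two forms in (2.3) are closed, so $U=(x,y)$ is a $C^1$ solution of
$$U_t+\partial_p\big[F(t,p,U)\big]=0,\qquad F=(H_y,H_x). \tag{2.4}$$
Along the solution write
$$B=F_U=\begin{pmatrix}b&m\\-a&b\end{pmatrix},\qquad a=KGR,\quad b=H_{xy},\quad m=GR^{-3}>0,$$
and let $T=\partial_t+b\,\partial_p$. Subscripts on $a,b,m,B$ denote total derivatives of these $C^1$ functions of $(t,p)$. Subscripts on $F$ denote partial derivatives.

By (2.3), $T=\partial_t+u\,\partial_x$ in the original coordinates. Hence, where $K=0$,
$$Ta=GR\,(K_t+uK_x),\qquad a_p=GR^2K_x/N. \tag{2.5}$$

The functions $p,y$ depend smoothly on $dX$. So if immersions $X_n$, inducing metrics of the form (2.1), converge in $C^2$ to a normalized $X$, then $U_n\to U$ in $C^1_{\rm loc}$. For such a sequence, wherever the metrics are uniformly smooth, $C^k$ bounds on $U_n$ give $C^k$ bounds on $X_n$. Indeed, one inverts the change of coordinates and recovers the frame from (2.3).

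## 3. Propagation of regularity for $C^1$ solutions

Let $U_n$ and $U$ be $C^1$ solutions of systems (2.4), with fluxes $F_n$ and $F$ as above. Assume that $U_n\to U$ in $C^1_{\rm loc}(\Omega)$, where $\Omega$ is open in the $(t,p)$-plane. Assume also that $F_n\to F$ in $C^\infty_{\rm loc}$ near the graph of $U$. The constant sequence $U_n=U$ is allowed.

Call a point *$k$-regular* if, on some neighbourhood of it, the derivatives $\partial_p^jU_n$, $j\le k$, are bounded in $L^2$ for large $n$. Call it *regular* if it is $k$-regular for all $k$. The $k$-regular points form an open set, and every point is 1-regular. We use three standard facts.

**(R1)** Points where $a>0$ are regular. There the system is elliptic with $C^1$-bounded coefficients, and interior Schauder theory applies repeatedly.

**(R2)** Near a $k$-regular point, $\partial_p^jU_n$ is bounded in $H^1$ for $j\le k-1$. It is therefore bounded in $L^q$ for all $q<\infty$, and in $L^\infty_tL^2_p$. To bound the $t$-derivative, use (2.4) and the one-dimensional Moser inequality $\|F(t,\cdot,U)\|_{H^k}\le C(1+\|U\|_{H^k})$ for bounded $U$.

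**(R3)** On a compact set of regular points, $U_n$ is bounded in $C^k$ for $n\ge n(k)$. This follows from (R2), using (2.4) to trade $t$-derivatives for $p$-derivatives.

**Proposition 3.** *Let $p=\gamma(t)$, $t\in I$, be a compact integral curve in $\Omega$ of the field $T$ of $U$. Suppose that $a>0$ at both ends, and that*
$$a_p<0\ \text{ at every point of $\gamma$ where }a=Ta=0. \tag{+}$$
*Let $k\geq1$. Suppose that the points of $\gamma$ are $k$-regular, and that the points of some strip $\{t\in I,\ \gamma(t)-\sigma_0<p<\gamma(t)\}$ are $(k+1)$-regular. Then the points of $\gamma$ are $(k+1)$-regular.*

**Proof.**

*Step 1: the multiplier.* A superscript $0$ denotes the value for the limit solution at $(t,\gamma(t))$. There is a smooth function $\beta(t)$ with $\beta^2m^0|a^0|<1/4$ on $I$ and
$$\Gamma(t):=\beta\,(Ta)^0-(2k+1)a_p^0-2|a_p^0|>0\quad\text{where }a^0=0. \tag{3.1}$$
Indeed, by (+), inequality (3.1) holds for $\beta=C(Ta)^0$ with $C$ large. Approximate this function by a smooth one, and cut it off outside a small neighbourhood of $\{a^0=0\}$.

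From now on all other quantities refer to $U_n$ with $n$ large, and we usually omit the index. The matrices
$$S=\begin{pmatrix}-\beta a&1\\1&\beta m\end{pmatrix},\qquad A=S(B-b)=\begin{pmatrix}-a&-\beta am\\-\beta am&m\end{pmatrix}$$
are symmetric. Fix $\lambda>0$ so small that $h=1+(\beta^2m+\lambda)a$ exceeds $1/2$ near $\gamma$. For $Z\in\mathbb R^2$ put $Y=(a^2Z_1^2+Z_2^2)^{1/2}$. Near $\gamma$,
$$AZ\cdot Z+h\,(aZ_1^2+mZ_2^2)=m(\beta aZ_1-Z_2)^2+\lambda a^2Z_1^2+hmZ_2^2\ \ge\ c_0Y^2. \tag{3.2}$$

*Step 2: localization and smoothing.* Let $\sigma>0$ be small. The positive constants $c_0,c_1,C_0,C_1$ will not depend on $\sigma$. Other constants may depend on it.

Choose an integral curve $\tilde\gamma$ of the limit field with $\gamma<\tilde\gamma<\gamma+\sigma$ on $I$. Let $\gamma_n$ be the integral curve of the field of $U_n$ with the same initial point as $\tilde\gamma$. Then $\gamma_n\to\tilde\gamma$ uniformly. Put
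$$D=\{t\in I,\ \gamma(t)-2\sigma<p<\gamma_n(t)\},\qquad \delta=\gamma_n(t)-p,\qquad\chi=\delta^2.$$
On $D$ we have $0<\delta<3\sigma$. Integrals and $L^2$ norms $\|\cdot\|$ are taken over $D$.

Let $\zeta=\zeta_1(t)\zeta_2(p-\gamma(t))$, where $\zeta_1,\zeta_2$ are smooth with values in $[0,1]$ and chosen as follows. The function $\zeta_1$ vanishes near the ends of $I$ and equals 1 outside two short closed end intervals on which $a^0>0$. The function $\zeta_2$ is nondecreasing, vanishes near $-2\sigma$, and equals 1 on $[-\sigma,\infty)$. Since $\gamma\in C^2$, we have $\zeta\in C^2$. For small $\sigma$, $D$ lies in a fixed compact set of $k$-regular points, and $D\cap\{\zeta\neq1\}$ lies in a fixed compact set of $(k+1)$-regular points.

Extend functions by zero to the left of $D$. For $\eta>0$ define
$$Jf(t,p)=J_\eta f(t,p)=\frac1\eta\int_0^\infty e^{-s/\eta}f(t,p-s)\,ds .$$
Then $\eta\partial_pJ=1-J$. Because $\chi$ decreases in $p$, we have $\chi|Jf|\le J(\chi|f|)$. Thus $\|\chi Jf\|\le\|\chi f\|$, and the same inequality holds on each line $t=\text{const}$. Set
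$$W=\zeta\,\partial_p^kU,\qquad V=JW,\qquad Z=V_p,\qquad E=\|\chi Z\|<\infty .$$
Then $W=V+\eta Z$, and $W$, $V$, $\eta Z$ are bounded in $L^2$. Our aim is to bound $E$ independently of $n$ and $\eta$.

Call a function $r$ *negligible* if, for each $\varepsilon>0$, we have $\|\chi r\|\le\varepsilon E+C_\varepsilon$ for all sufficiently small $\eta$, uniformly in large $n$. If $r$ is negligible, so is $Jr$.

The matrices $B_p$ are equicontinuous. Hence $|J(B_pZ)-B_pJZ|$ is at most a one-sided convolution of $|Z|$ with a kernel whose $L^1$ norm tends to 0 with $\eta$. This difference is therefore negligible.

*Step 3: the equation for $Z$.* We claim that
$$V_t+BZ\ \text{ is bounded in }L^2, \tag{3.3}$$
$$r:=Z_t+BZ_p+(k+1)B_pZ+B_pJZ\ \text{ is negligible}. \tag{3.4}$$

Differentiating (2.4) $k$ times in $p$ gives, in distributions, $W_t+BW_p+\mathcal N=f$. For $k=1$,
$$\mathcal N=q(W):=F_{UU}(W,W)+2F_{Up}W,$$
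$$f=(\zeta_t+B\zeta_p)U_p+(\zeta^2-\zeta)F_{UU}(U_p,U_p)-\zeta F_{pp}.$$
For $k\ge2$,
$$\mathcal N=(k+1)B_pW,\qquad f=(\zeta_t+B\zeta_p)\partial_p^kU-\zeta P_k.$$
Here $P_k$ is a polynomial in $\partial_pU,\dots,\partial_p^{k-1}U$ with coefficients smooth in $(t,p,U)$, and each monomial contains at most $k+1$ derivatives in total.

By (R2) and the choice of $\zeta$, the function $f$ is bounded in $L^2$. So is $f_p$ if $k\le2$. If $k\ge3$, then
$$|f_p|\le C|U_{pp}||W|+(\text{a function bounded in }L^2). \tag{3.5}$$

Since $BW_p=(1+\eta\partial_p)(BZ)-\eta B_pZ$, applying $J$ gives
$$V_t+BZ=J(\eta B_pZ-\mathcal N+f).$$
This proves (3.3). Differentiating in $p$, we get
$$Z_t+BZ_p+J(B_pZ)+\partial_pJ\mathcal N=Jf_p.$$
It remains to show that $Jf_p$ and $\partial_pJ\mathcal N-(k+1)B_pZ$ are negligible.

*Case $k=1$.* The functions $W$ are bounded and equicontinuous, so $V-W\to0$ uniformly as $\eta\to0$. With $\bar W=(V+W)/2$ we have $q(W)=q(V)+\eta\, q'(\bar W)Z$. Hence
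$$\partial_pJ\mathcal N=J\big(q'(V)Z+O(1)\big)+(1-J)\big(q'(\bar W)Z\big),$$
which differs from $q'(W)Z$ by a negligible term. Also $q'(W)=2B_p+O(1-\zeta)$. Since $1-\zeta$ is nonincreasing in $p$, we have $(1-\zeta)|Z|\le J((1-\zeta)|W_p|)$, and the right side is bounded in $L^2$. This settles the case $k=1$.

For $k\ge2$, the decomposition $W=V+\eta Z$ gives
$$\partial_pJ(B_pW)=B_pZ+J(B_{pp}V),\qquad |B_{pp}|\le C(1+|U_{pp}|).$$
In view of (3.5), it suffices to show that $|U_{pp}||V|$ is negligible and, when $k\ge3$, that $\eta J(|U_{pp}||Z|)$ is negligible.

*Case $k\ge3$.* By (R2), $U_{pp}$ is bounded in $L^\infty_tL^2_p$. Therefore
$$\big\|\chi|U_{pp}||V|\big\|^2\le C\int_I\sup_p|\chi V|^2dt\le C\|\chi V\|\,\|(\chi V)_p\|\le C(1+E).$$
Moreover, $J$ maps $L^1_p$ to $L^2_p$ with norm at most $\eta^{-1/2}$. So $\|\chi\eta J(|U_{pp}||Z|)\|\le C\eta^{1/2}E$.

*Case $k=2$.* Since $U_{pp}=V+\eta Z+(1-\zeta)U_{pp}$,
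$$|U_{pp}||V|\le2|V|^2+\eta|V||Z|+(1-\zeta)^2|U_{pp}|^2 .$$
The last term is bounded in $L^2$ by (R2). We have $V=\partial_pJ(\zeta U_p)+O(1)$, so $\eta V=(1-J)(\zeta U_p)+O(\eta)$ tends to 0 uniformly. The middle term is thus negligible.

For the first term, fix $\varepsilon>0$. By equicontinuity there is $\eta_0$ such that $v=(J_\eta-J_{\eta_0})(\zeta U_p)$ satisfies $|v|\le\varepsilon$ for $\eta\le\eta_0$. Also $V=v_p+O_\varepsilon(1)$. For each component, integration by parts gives
$$\int\chi^2V_i^4\le-\int v_i\,(3\chi^2V_i^2Z_i+2\chi\chi_pV_i^3)+C_\varepsilon\int\chi^2|V_i|^3\le(3\varepsilon E+C_\varepsilon)\,\|\chi V_i^2\| .$$
The left side is finite because $V$ is bounded for fixed $\eta$. Hence $|V|^2$ is negligible, and (3.4) is proved.

*Step 4: the energy inequality.* Extend $\chi Z$ by zero. It has compact support, and both it and $(\partial_t+B\partial_p)(\chi Z)$ lie in $L^2$. The matrices $S$ and $SB$ are symmetric and $C^1$. Friedrichs' mollifier lemma [1] therefore justifies multiplying (3.4) by $2\chi^2SZ$ and integrating by parts:
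$$4\int\delta^3S(B-\gamma_n')Z\cdot Z+\int\chi^2\mathcal M Z\cdot Z+2\int\chi^2SB_pJZ\cdot Z=2\int\chi^2Sr\cdot Z,$$
where $\mathcal M=2(k+1)SB_p-S_t-(SB)_p$. We examine the three terms on the left.

Because $\gamma_n$ is an integral curve, $|b-\gamma_n'|\le C_0\delta$. Also $|SZ\cdot Z|\le C_0Y|Z|$. So the first integrand is $4\delta^3AZ\cdot Z+O(\chi^2Y|Z|)$.

Direct computation gives $\mathcal M_{11}=\beta\,Ta-(2k+1)a_p+O(|a|)$. Hence
$$\mathcal MZ\cdot Z=\big(\beta\,Ta-(2k+1)a_p\big)Z_1^2+O(Y|Z|).$$

Finally, $(SB_p)_{11}=-a_p-\beta ab_p$, so
$$SB_pJZ\cdot Z=-a_pZ_1JZ_1+O\big(Y|JZ|+|Z||JZ_2|\big).$$

All these implied constants are independent of $\sigma$. Replace $a_p$ and $Ta$ by $a_p^0$ and $(Ta)^0$, which depend on $t$ alone. The error is at most $\omega E^2$, where $\omega$ is as small as we like for $\sigma$ small and $n$ large. For each $t$,
$$\Big|\int\chi^2Z_1JZ_1\,dp\Big|\le\int\chi^2Z_1^2\,dp.$$
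We obtain
$$4\int\delta^3AZ\cdot Z+\int\chi^2\,\Gamma Z_1^2\le C_0E\|\chi Y\|+\omega E^2+C_0E\|\chi r\|. \tag{3.6}$$

*Step 5: a Jacobian identity.* Put $\xi=\delta^3h$, so that $|\nabla\xi|\le C\chi$. By (3.3), $V\in H^1(D)$ and
$$\int\xi\det(V_t,V_p)=\int V_1\,(\xi_p\,\partial_tV_2-\xi_t\,\partial_pV_2)=O(1+E).$$
Since $\det(BZ,Z)=aZ_1^2+mZ_2^2$, a second use of (3.3) yields
$$\int\delta^3h\,(aZ_1^2+mZ_2^2)=O(1+E).$$
By (3.2) and $\delta<3\sigma$, the first term of (3.6) is therefore at least $c_0\sigma^{-1}\|\chi Y\|^2-C(1+E)$.

By (3.1) and compactness, $\Gamma Z_1^2+C_1Y^2\ge c_1|Z|^2$ near $\gamma$ for suitable $c_1,C_1$. Thus
$$\Big(\frac{c_0}\sigma-C_1\Big)\|\chi Y\|^2+c_1E^2\le C_0E\|\chi Y\|+(\omega+C_0\varepsilon)E^2+C_\varepsilon(1+E).$$
Choose $\sigma$ and then $\varepsilon$ small. It follows that $E\le C$ for all large $n$ and small $\eta$.

Letting $\eta\to0$ bounds $\chi W_p$ in $L^2$. Since $\tilde\gamma>\gamma$, this proves $(k+1)$-regularity on $\gamma$ outside the two end intervals. On those intervals (R1) applies. ∎

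The substitution $(t,p)\mapsto(-t,-p)$ preserves the form of (2.4). So regularity also propagates from right to left, provided $a_p>0$ wherever $a=Ta=0$.

## 4. Islands

Let $\Lambda\ge1$. A *$\Lambda$-island* is a smooth metric (2.1) on a closed rectangle $Q$ with the following properties, for some $r>0$.

**(I1)** The interior of $Q$ contains $\{|t|\le r,\ |x|\le(2\Lambda+1)r\}$. We have $K(0,0)<0$, and $K>0$ outside the open square $\{|t|,|x|<r\}$.

**(I2)** If $K=0$ and $K_t+vK_x=0$ at $(t,x)$ for some $|v|\le\Lambda$, then $K_x\cdot(x-v't)>0$ for all $v'$ with $|v'-v|\le1$.

A $C^2$ isometric immersion of the island is *admissible* if its normal lies in an open hemisphere and, on $Q$,
$$N\ne0,\qquad |u|<\Lambda,\qquad \max u-\min u<1 .$$
An orthogonal transformation of $\mathbb R^3$ makes it normalized. For a normalized $X$, we identify points of $Q$ with their coordinates $(t,p)$. We write $\gamma_s$ for the integral curve of $T$, over $|t|\le r$, through the point $(t,x)=(0,s)$.

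**Proposition 4.** *Let $X$ be a normalized admissible immersion of an island $(Q,g)$. Let $X_n\to X$ in $C^2(Q)$, where $X_n$ induces a smooth metric $g_n$ of the form (2.1).*

(a) *If $g_n\to g$ in $C^\infty_{\rm loc}(Q\setminus\{0\})$, then all interior points of $Q$ outside $\gamma_0$ are regular.*

(b) *If $g_n\to g$ in $C^\infty(Q)$, then all interior points are regular. In particular, $X$ is smooth in the interior of $Q$.*

**Proof.** The field $T$ is $C^1$ in $(t,p)$, and its integral curves satisfy $dx/dt=u$. By (I1), the curves $\gamma_s$ with $|s|\le(\Lambda+1)r$ foliate a compact region in the interior of $Q$. On the boundary of this region and outside it, $K>0$, so (R1) applies there.

At a point $(t,x)$ of $\gamma_s$ we have $s=x-v't$, where $v'$ is an average of values of $u$. If $a=Ta=0$ at that point, then (2.5) and (I2) give $s\,a_p>0$. Hence $\gamma_s$ satisfies (+) for $s\le0$, and the reversed condition for $s\ge0$.

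Suppose all curves $\gamma_s$ with $s<0$ are $k$-regular. The leftmost curve is regular. Being $(k+1)$-regular is an open condition on $s$, and by Proposition 3 there is no first $s<0$ at which it fails. By induction on $k$, all these curves are regular. The curves with $s>0$ are treated symmetrically, which proves (a).

In case (b), Proposition 3 also applies to $\gamma_0$, for each $k$ in turn. Taking $X_n=X$ gives the smoothness of $X$. ∎

## 5. A generic island has no admissible immersion

**Proposition 5.** *Let $(Q,g)$ be a $\Lambda$-island, and let $\mathcal D\subset\{K<0\}$ be a closed disc centred at the origin. There are arbitrarily $C^\infty$-small functions $\psi$ supported in $\mathcal D$ such that $g_\psi=g+\psi\,dt^2$ is a $\Lambda$-island with no admissible immersion.*

**Proof.**

*Step 1: category.* In the Fréchet space of smooth functions supported in $\mathcal D$, let $\mathcal B$ be the open set of those $\psi$ for which $g_\psi$ is a metric with negative curvature on $\mathcal D$. Each such $g_\psi$ is a $\Lambda$-island.

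Let $\mathcal S\subset\mathcal B\times C^2(Q;\mathbb R^3)$ consist of the pairs $(\psi,X)$ with $X$ normalized and admissible for $g_\psi$. Let $\pi$ be the projection to $\mathcal B$. We show that each point of $\mathcal S$ has a neighbourhood $\mathcal U$ in $\mathcal S$ with $\pi(\mathcal U)$ nowhere dense. Since $\mathcal S$ is separable and metrizable, countably many such neighbourhoods cover it. Then $\pi(\mathcal S)$ is meagre, and Baire's theorem finishes the proof.

Fix a rectangle $Q'$ in the interior of $Q$ that still satisfies (I1). By Proposition 4(b), each point of $\mathcal S$ has a neighbourhood $\mathcal U$ whose immersions are bounded in $C^3(Q')$. Otherwise a sequence converging to that point would contradict (R3). Shrink $\mathcal U$ so that all $C^2(Q')$ limits of its immersions satisfy the strict inequalities that define normalized admissible immersions.

Suppose that $\pi(\mathcal U)$ is dense in a nonempty open set $\mathcal O\subset\mathcal B$. Fix $\psi_*\in\mathcal O$ and put $g_*=g_{\psi_*}$. Fix a smooth function $\varphi\ge0$, not identically zero, supported in the unit disc. For a sufficiently large integer $\ell\ge3$, the function $\psi_*-\varepsilon^\ell\varphi(\cdot/\varepsilon)$ lies in $\mathcal O$ for all small $\varepsilon$. So, with $\varepsilon=1/n$, there are $(\psi_n,X_n)\in\mathcal U$ such that
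$$\big\|\psi_n-\psi_*+\varepsilon^\ell\varphi(\cdot/\varepsilon)\big\|_{C^n}\le\varepsilon^n. \tag{5.1}$$
Pass to a subsequence with $X_n\to X$ in $C^2(Q')$. Then $X$ is normalized and admissible for $(Q',g_*)$. By Proposition 4, each $X_n$ is smooth on $Q'$, and the interior points of $Q'$ off the curve $\gamma_0$ of $X$ are regular.

*Step 2: uniform bounds outside a disc of radius $O(\varepsilon)$.* We claim that there are $C_*\ge1$ and $r_0>0$ such that, for each $k$ and for large $n$,
$$X_n\ \text{ is bounded in $C^k$ on }\ \{C_*\varepsilon\le|(t,x)|\le r_0\}. \tag{5.2}$$

Let $p_n$ be the $p$-coordinate of the origin for $X_n$, and let $b_0$ be the value of $b$ at the origin for $X$. Put $s=p-p_n-b_0t$. For the limit solution, $B-b_0$ has the real nonzero eigenvalues $\pm\sqrt{-am}$ at the origin. So on a fixed neighbourhood of $(t,s)=(0,0)$, the solution $U_n$ satisfies
$$U_s+\mathcal A_n(t,s,U)\,U_t=\mathcal G_n(t,s,U),$$
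where the eigenvalues of $\mathcal A_n$ are real, uniformly separated, and of modulus less than a constant $L$.

The support of $\varphi(\cdot/\varepsilon)$ lies in a box $\{|t|,|s|\le C\varepsilon\}$. Outside this box, (5.1) bounds each partial derivative of $\mathcal A_n$ and $\mathcal G_n$ along the solution.

In the limit coordinates, $\gamma_0$ is tangent to $s=0$ at the origin. For a small fixed $\sigma$, the segments $\{s=\pm\sigma,\ |t|\le2L\sigma\}$ therefore miss $\gamma_0$. By (R3), each derivative of $U_n$ is bounded on them.

Let $|t|\le L\sigma$ and $-\sigma\le s\le0$. If $s<-C\varepsilon$ or $|t|>(1+L)C\varepsilon$, then the triangle
$$\{(t',s'):\ -\sigma\le s'\le s,\ |t'-t|\le L(s-s')\}$$
misses the box. On this triangle we bound $W=\partial_t^jU_n$ by induction on $j\ge2$, starting from the known $C^1$ bound. The differentiated equation gives $|W_s+\mathcal A_nW_t|\le C_j(1+|W|)$. Multiply by the left eigenvectors of $\mathcal A_n$, which are bounded in $C^1$, and integrate along the backward characteristics. These stay in the triangle, so Gronwall's inequality bounds $W$. The equation then bounds the other derivatives.

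For $s\ge0$, start from the segment $s=\sigma$ instead. The changes of coordinates are uniformly bi-Lipschitz, so (5.2) follows.

*Step 3: a saddle surface cannot be shrunk locally.* Let $\mathcal D_n$ be the disc of radius $2C_*\varepsilon$, and let $\mathcal C_n$ be the annulus $\{C_*\varepsilon\le|(t,x)|\le2C_*\varepsilon\}$. Let $P_n$ be the Taylor polynomial of $X_n$ of degree $\ell+1$ at a point of $\mathcal C_n$, and put $Y=X_n-P_n$. By (5.2), the coefficients of $P_n$ are bounded. Integrating along paths of length $O(\varepsilon)$ in $\mathcal C_n$ gives
$$Y=O(\varepsilon^{\ell+2}),\qquad dY=O(\varepsilon^{\ell+1})\qquad\text{on }\mathcal C_n.$$

Let $h_n=dP_n\cdot dP_n$. Then $h_n-g_*=O(\varepsilon^{\ell+1})$ on $\mathcal C_n$. The same estimate holds on $\mathcal D_n$. Indeed, on $\mathcal D_n$ the tensor $h_n-g_*$ is within $O(\varepsilon^{\ell+1})$ of a polynomial of degree $\ell$. The supremum of such a polynomial on $\mathcal D_n$ is at most a fixed multiple of its supremum on $\mathcal C_n$. By (5.1),
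$$g_{\psi_n}-h_n=-\varepsilon^\ell\varphi(\cdot/\varepsilon)\,dt^2+O(\varepsilon^{\ell+1})\qquad\text{on }\mathcal D_n. \tag{5.3}$$

Pass to a subsequence along which $P_n$ converges. At its base point, $P_n$ has the same first and second fundamental forms as $X_n$. The limit is therefore an immersion near the origin, with negative curvature there. Choose linear coordinates $(w^1,w^2)$ in which its second fundamental form at the origin is $\operatorname{diag}(1,-1)$.

For a symmetric matrix field $\Pi$, the equation $\partial_i(\Pi^{ij}\partial_jP_n)=0$ is equivalent to
$$\partial_i\Pi^{ij}+\Gamma^j_{ik}\Pi^{ik}=0\quad(j=1,2),\qquad \mathrm{II}_{ij}\Pi^{ij}=0.$$
Here the Christoffel symbols and $\mathrm{II}$ are those of $P_n$. Use the last equation to eliminate $\Pi^{22}$. The first two then form a linear system for $(\Pi^{11},\Pi^{12})$, in Cauchy–Kovalevskaya form with respect to $w^1$. Take its formal power series solution with data $(1,0)$ on $w^1=0$, truncated at degree $\ell+1$. This gives fields $\Pi_n$, uniformly smooth near the origin, with $\Pi_n(0)\to\mathrm{Id}$ and
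$$\partial_i(\Pi_n^{ij}\partial_jP_n)=O(\varepsilon^{\ell+1})\quad\text{on }\mathcal D_n.$$

For large $n$, $\Pi_n$ is uniformly positive definite on $\mathcal D_n$. Hence
$$\int_{\mathcal D_n}\Pi_n^{ij}(g_{\psi_n}-h_n)_{ij}=\int_{\mathcal D_n}\big(2\Pi_n^{ij}\,\partial_jP_n\cdot\partial_iY+\Pi_n^{ij}\,\partial_iY\cdot\partial_jY\big)\ \ge\ -C\varepsilon^{\ell+3}.$$
In the last step we dropped the nonnegative second term and integrated the first by parts. We used that $Y$ is bounded on $\mathcal D_n$ and is $O(\varepsilon^{\ell+2})$ on its boundary.

By (5.3), however, the left side is at most $-c\,\varepsilon^{\ell+2}$ for some $c>0$. This is a contradiction for large $n$. ∎

## 6. Proof of Theorem 1

We work in a small compact coordinate neighbourhood of $o$ in which the hypotheses hold, and shorten $\Sigma$ to an open arc in its interior. Distances refer to $g_0$, and $\tau$ is the unit tangent of $\Sigma$.

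### Inserting one island

**Lemma 6.** *Let $P\in\Sigma$, let $D$ be an open disc centred at $P$, and let $\Lambda\ge1$. There are arbitrarily $C^\infty$-small perturbations of $g_0$, compactly supported in $D$, that contain a $\Lambda$-island $Q\subset D$ with no admissible immersion. On $Q$, the frame $(\partial_x,\partial_t)$ can be taken within $1/\Lambda$ of $(\tau,\nabla\rho)(P)$ in the fixed chart.*

**Proof.** By hypothesis, $\operatorname{Hess}K_0(P)$ is positive semidefinite and has $\tau$ in its kernel. Choose $\varphi_1,\varphi_2\in C_c^\infty(D)$ with $\Delta_{g_0}\varphi_1=-\operatorname{dist}(\cdot,P)^2$ and $\Delta_{g_0}\varphi_2=1$ near $P$. Near $P$, the curvature of $g'=e^{2(\lambda\varphi_1+\delta\varphi_2)}g_0$ is a positive multiple of $k-\delta$, where
$$k=K_0+\lambda\operatorname{dist}(\cdot,P)^2.$$

Fix a small $\lambda>0$. Take Fermi coordinates (2.1) for $g'$ along the geodesic through $P$ in the direction $\nabla\rho$. Thus $t$ is arclength on this geodesic, and $\partial_x$ is a positive multiple of $\tau$ at $P$. These coordinates depend smoothly on $\delta$. Uniformly for small $\delta$,
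$$k=\alpha_1x^2+\alpha_2t^2+O(|(t,x)|^3),\qquad 0<c\le\alpha_1\le\alpha_2,$$
with the corresponding expansion for $dk$.

Suppose that $k_t+vk_x=0$ at a small nonzero $(t,x)$, where $|v|\le\Lambda$. Then $x\ne0$ and $t=-v\alpha_1x/\alpha_2+O(x^2)$. If $|v'-v|\le1$, then $vv'\ge-1/4$, so
$$k_x\cdot(x-v't)=2\alpha_1x^2\Big(1+vv'\frac{\alpha_1}{\alpha_2}\Big)+O(|x|^3)>0 .$$
Choose $r$ and $Q$ small, and then $\delta>0$ small. Then (I1) and (I2) hold for $g'$. The condition on the frame holds when $\lambda$, $Q$ and $\delta$ are small. Now apply Proposition 5. ∎

### The metric

For small $s>0$ define the positive nondecreasing functions
$$\kappa(s)=\min\{K_0:\rho\ge s\},\qquad \mu(s)=s^2\kappa(s^3).$$

Choose disjoint closed discs $D_j$, $j\geq1$, centred on $\Sigma$ and not containing $o$, whose radii tend to 0 and whose union is dense in $\Sigma$. With $l_j=\operatorname{dist}(o,D_j)$, require also that
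$$\operatorname{length}(D_j\cap\Sigma)\le2^{-j}\mu(l_j). \tag{6.1}$$
To find such discs, run through a countable dense subset of $\Sigma\setminus\{o\}$, adding a sufficiently small disc at each point not yet covered.

Apply Lemma 6 in the interior of $D_j$ with $\Lambda=j$. This gives a metric $g_j$ and an island $Q_j$. Take the perturbation so small that $\|g_j-g_0\|_{C^j}\le2^{-j}$ and
$$|K_{g_j}-K_0|\le\tfrac12\kappa\big(l_j^2\mu(l_j)\big). \tag{6.2}$$
Set
$$g=g_0+\sum_j(g_j-g_0).$$
The series converges in $C^\infty$ and can be made arbitrarily small, so $g$ is a smooth metric. It equals $g_j$ on $D_j$. It has the same Taylor series as $g_0$ at every point outside $\bigcup D_j$, including $o$.

Suppose that $X$ is a $C^2$ isometric immersion of a neighbourhood of $o$ for $g$. Let $\mathcal E$ be the part of $\Sigma\setminus\bigcup D_j$ in that neighbourhood.

### The normal is almost constant along $\Sigma$

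We claim that $\mathrm{II}(\tau,\tau)=0$ on $\mathcal E$. Let $q\in\mathcal E$. A subsequence of the discs converges to $q$. Along this subsequence, uniformly on $Q_j$,
$$N\to\mathrm{II}_q(\tau,\tau),\qquad M\to\mathrm{II}_q(\tau,\nabla\rho),\qquad\nu\to\nu(q).$$
If $\mathrm{II}_q(\tau,\tau)\ne0$, then $u$ converges uniformly to a constant, and $X|_{Q_j}$ is admissible for large $j$. This is impossible, which proves the claim.

Since $K=0$ on $\mathcal E$, Gauss's equation now gives $\mathrm{II}(\tau,\cdot)=0$ there, that is, $d\nu(\tau)=0$. By (6.1), whenever the arc of $\Sigma$ from $o$ to $q$ lies within a small distance $l$ of $o$,
$$|\nu(q)-\nu(o)|\le C\mu(l). \tag{6.3}$$

### The normal must turn along a chord

Near $o$, write the surface as the graph of a $C^2$ function $z$ over its tangent plane at $o$. In these $C^2$ coordinates the Christoffel symbols vanish at $o$. So the ordinary Hessian of $\rho$ at $o$ equals the covariant one. It is negative on $\tau$, because the curvature vector of $\Sigma$ points into $\{\rho>0\}$.

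For small $l$, take $q\in\Sigma$ at coordinate distance $l/2$ from $o$. Parametrize the straight chord from $o$ to $q$ by $s\in[0,l/2]$, and let $e$ be its unit direction. Both the chord and the arc lie within distance $l$ of $o$, and $e\to\pm\tau$ as $l\to0$. Along the chord, $\rho$ is therefore uniformly concave and vanishes at both ends. Hence
$$\rho\ge c\,s\,(l/2-s),$$
with $c>0$ independent of $l$.

On the interval $\mu(l)\le s\le l/2-\mu(l)$ this gives $\rho\ge l^2\mu(l)$ for small $l$. Every disc that meets the chord has $l_j\le l$. By (6.2), $K\ge K_0/2>0$ on this interval.

Since $\det D^2z\ge K$ there and $D^2z$ is bounded, $z_{ee}$ has constant sign on the interval and satisfies $|z_{ee}|\ge cK_0$. On the middle third of the chord we have $\rho\ge l^3$, so $K_0\ge\kappa(l^3)$. Integrating $z_{ee}$ along the chord gives
$$|z_e(q)-z_e(o)|\ge c\,l\,\kappa(l^3)-C\mu(l).$$
By (6.3), the left side is at most $C\mu(l)$. Since $\mu(l)=l^2\kappa(l^3)$, we obtain $c\le Cl$ for all small $l$, a contradiction. This proves Theorem 1. ∎
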